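# Convergence and quasi-optimality of dynamical Tucker approximation (MCTDH) for generic initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** Existing error bounds for dynamical low-rank approximation are conditional. They assume either lower bounds on singular values or that the vector field is almost tangent to the low-rank manifold. We remove both assumptions for a class of linear evolution equations in three or more modes, including Schrödinger equations with smooth potentials. For almost every initial state with respect to natural Gaussian measures, the multiconfiguration time-dependent Hartree (MCTDH) approximation is quasi-optimal on every bounded time interval, with a constant independent of the rank. The same holds for the Tucker projector-splitting integrator. For every square-integrable initial state on a torus and every analytic potential, MCTDH converges at an explicit rate after a small random perturbation of its starting value. Without genericity, convergence can fail.

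## 1. Introduction

Dynamical low-rank approximation replaces $\dot\psi=F\psi$ by its projection onto the tangent spaces of the manifold of tensors of multilinear rank $\mathbf r$ [KL10]. For the Schrödinger equation this is MCTDH [MMC]. The basic questions are whether the result converges to $\psi$ as $\mathbf r\to\infty$, and whether it is about as accurate as the best approximation of that rank.

**Previous results.** There are two kinds of error bound.

1. *Curvature-dependent bounds.* The quasi-optimality estimates of Lubich [L05] and Koch and Lubich [KL10] degenerate as the smallest retained singular value tends to zero, which it must as the rank grows. Conte and Lubich [CL] bound the MCTDH error in terms of a best-approximation error and lower bounds on singular values. They obtain convergence under additional conditions on the wave function and point to possible failure otherwise. Well-posedness holds as long as the density matrices stay invertible [KL07].

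2. *Robust bounds.* Lubich, Vandereycken and Walach [LVW], extending [KLW], bound the error of the Tucker projector-splitting integrator by $c_1h+c_2\varepsilon$, independently of singular values. Here $h$ is the step size and $\varepsilon$ is an *assumed* bound on the normal component of the vector field. Recent integrators have higher order in $h$ [ZH, KS], but their analysis retains such an assumption. These results do not show that $\varepsilon\to0$ as the rank grows.

Quasi-optimal rank bounds are known for a different method, iterative thresholding [BJSV].

**New results.** We prove:

- quasi-optimality, uniformly in the rank, for almost every initial state (Theorem 1);
- the same for the integrator of [LVW], with no $\varepsilon$ term and, for autonomous problems, no $h$ term (Theorem 2);
- convergence with a rate for every initial state, under random initialization (Theorem 3).

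The main idea is that a generic exact solution has one-body density matrices that stay comparable to a fixed operator. This forces the normal component at any approximation to be at most a constant times the error of that approximation. Gronwall's lemma then applies without curvature bounds.

## 2. Setting and results

### 2.1 The equation

Let $\mathcal H=\bigotimes_{i=1}^d\ell^2(J_i;\mathbb C)$. Each index $j\in J_i$ has a *level* $\lambda(j)\ge1$, and
$$\#\{j\in J_i:\lambda(j)\le R\}\asymp R^{p_i}\qquad(R\ge1)$$
for some $p_i\ge1$. The level of a multi-index is the largest level of its entries. Put $D=\sum p_i$ and $q_i=D-p_i$. We assume
$$p_i<q_i\quad\text{for all }i .$$
This holds for any $d\ge3$ modes of equal dimension.

Fix $s>D/2$ and $a\ge0$, and define the increasing functions
$$\varphi(\lambda)=\lambda^se^{a\lambda},\qquad \omega_i(\lambda)=\lambda^{-q_i/2}\varphi(\lambda).$$
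Evaluated at the levels, they define diagonal operators $\varphi$ on $\mathcal H$ and $\Omega_i$ on $\ell^2(J_i)$. Both have Hilbert–Schmidt inverses.

Write $u_{(i)}$ for the mode-$i$ unfolding of $u$, and set
$$\gamma_i(u)=u_{(i)}u_{(i)}^*,\qquad \|u\|_\varphi=\|\varphi u\|,\qquad |u|_i=\|\Omega_iu_{(i)}\|_{\rm op}\le\|u\|_\varphi .$$
Unmarked norms are Hilbert or Hilbert–Schmidt norms. The norms $\|\cdot\|_\varphi$ and $|\cdot|_i$ may be infinite. They are lower semicontinuous on $\mathcal H$, so integrals and Dyson series can be estimated in them as usual.

We study $\dot\psi=F(t)\psi$ on $[0,T]$, where $T$ is arbitrary and $F(t)$ is linear and strongly continuous. Its propagator is $\Phi(t)$. We always assume
$$\|F(t)u\|\le L\|u\|,\qquad \|F(t)u\|_\varphi\le L\|u\|_\varphi. \tag{A}$$
For the time-discrete result we also assume
$$|F(t)u|_i\le L|u|_i\qquad(i=1,\dots,d). \tag{B}$$

**Schrödinger equations.** Consider $H_0+V$ with $H_0=-\frac12\Delta$ and $V$ real. The free propagator is a tensor product of unitaries. It preserves ranks, tangent spaces and errors, so MCTDH is equivalent to its interaction-picture form with
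$$F(t)=-\mathrm i\,e^{\mathrm itH_0}Ve^{-\mathrm itH_0}.$$

* On $\prod_i\mathbb T^{p_i}$, use the Fourier basis and $\lambda(k)=1+|k|_\infty$. Then (A) and (B) hold if
$$\sum_k|\hat V(k)|\,\varphi(1+|k|_\infty)<\infty. \tag{1}$$
Indeed, the $k$th Fourier mode of $V$ contributes a tensor product of shifts and diagonal unitaries. Such a shift changes each weight by a factor of at most $\varphi(1+|k|_\infty)$.

* On $\prod_i\mathbb R^{m_i}$, use the Hermite basis, $\lambda(k)=(1+|k|)^{1/2}$, $p_i=2m_i$, $a=0$ and integer $s$. Then $\|u\|_\varphi^2\asymp\sum_{|\alpha|+|\beta|\le s}\|x^\alpha\partial^\beta u\|^2$. Hence (A) holds if $V$ and its derivatives up to order $s$ are bounded.

### 2.2 The approximations

For $Y$ of finite multilinear rank, let $P_i$ and $Q_i$ be the orthogonal projections onto the column and row spaces of $Y_{(i)}$. Put $\Pi=\bigotimes P_i$ and $P^\perp=I-P$. The tangent projection at $Y$ is [KL10]
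$$\mathcal P_Yu=\Pi u+\sum_i\operatorname{Ten}_i\big(P_i^\perp u_{(i)}Q_i\big), \tag{2}$$
where $\operatorname{Ten}_i$ reverses the unfolding. It satisfies
$$\|u-\mathcal P_Yu\|^2\le\sum_i\|P_i^\perp u_{(i)}Q_i^\perp\|^2. \tag{3}$$
To see this, split $\mathcal H$ into $2^d$ blocks by choosing $P_i$ or $P_i^\perp$ in each mode. The $i$th projection on the right equals $I-\mathcal P_Y$ on the block with $\perp$ only in mode $i$. It is the identity on blocks with $\perp$ in mode $i$ and in another mode.

A **Dirac–Frenkel solution** of rank at most $\mathbf r$ is a Lipschitz path of such tensors with $\dot Y=\mathcal P_YFY$ almost everywhere. It is the classical MCTDH solution as long as the rank equals $\mathbf r$. Proposition 7 shows that such a solution exists on all of $[0,T]$ for every starting value of rank at most $\mathbf r$. Our estimates hold for every such solution.

More generally, call a Lipschitz path **admissible** if for almost every $t$ there are orthogonal projections $P_i$ such that $\Pi=\bigotimes P_i$ satisfies
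$$\Pi Y=Y,\qquad\|\dot Y-FY\|\le\|(I-\Pi)FY\|. \tag{4}$$
Dirac–Frenkel solutions are admissible, because the tangent space contains the range of $\Pi$. For the same reason, so are multilayer MCTDH solutions when the modes are the branches at one node of the tree.

The regularized MCTDH equations used in practice [BJWM] also give admissible paths. There $P_i$ projects onto the span of the orbitals, and $Q_i$ in (2) is replaced by
$$Q_{i,\eta}=Y_{(i)}^*(\gamma_i(Y)+\eta)^{-1}Y_{(i)},\qquad \eta>0. \tag{5}$$
Since $0\le Q_{i,\eta}\le Q_i$, condition (4) holds.

### 2.3 Main theorems

Let $\zeta$ have independent standard complex Gaussian entries. For $R\ge1$ put
$$Z=\varphi^{-1}\zeta,\qquad \varphi_R=\max(\varphi,\varphi(R)),\qquad Z_R=\varphi_R^{-1}\zeta .$$
The law of $Z$ has full support in $\mathcal H$. Let $\delta_{\mathbf r}(u)$ be the distance from $u$ to the tensors of multilinear rank at most $\mathbf r$. The truncated higher-order SVD (HOSVD) has error at most $\sqrt d\,\delta_{\mathbf r}(u)$.

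**Theorem 1 (quasi-optimality).** *Let $\psi(0)=v+\rho Z$, where $\|v\|_\varphi<\infty$ and $\rho>0$ are arbitrary. Almost surely there is $C<\infty$ with the following properties.*

*(a) Every admissible path satisfies $\|Y(t)-\psi(t)\|\le C\|Y(0)-\psi(0)\|$ for $t\le T$.*

*(b) For every $\mathbf r$, every admissible path starting from the rank-$\mathbf r$ HOSVD of $\psi(0)$ satisfies*
$$\|Y(t)-\psi(t)\|\le C\,\delta_{\mathbf r}(\psi(t)),\qquad 0\le t\le T .$$

*In particular, MCTDH converges to $\psi$ uniformly on $[0,T]$ as $\min r_i\to\infty$.*

The theorem also holds for $d\ge3$ bosons or fermions. Assume that the modes are identical and that $F$ commutes with permutations, and replace $\psi(0)$ by $\mathcal S\psi(0)$, where $\mathcal S$ is the symmetrizer or antisymmetrizer. Solutions of bosonic MCTDH and of multiconfiguration Hartree–Fock are admissible, since $\Pi FY$ is tangent to their manifolds.

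Next we recall the projector-splitting integrator with exactly solved substeps, in the form of Algorithm 2 of [LVW]. That paper proves it equivalent to its nested Algorithm 1. To advance $Y\in\bigotimes U_k$ from $t_0$ to $t_1=t_0+h$, do the following for $i=1,\dots,d$.

1. Let $Q$ act on the modes other than $i$. It projects orthogonally onto an $r_i$-dimensional subspace of $\bigotimes_{k\ne i}U_k$, chosen so that $QY=Y$. Solve $\dot K=QFK$ with $K(t_0)=Y$.
2. Replace $U_i$ by an $r_i$-dimensional space containing the columns of $K(t_1)_{(i)}$. Let $P$ project onto it.
3. Solve $\dot S=PQFS$ backwards from $S(t_1)=K(t_1)$, and replace $Y$ by $S(t_0)$.

Finally, advance $Y$ from $t_0$ to $t_1$ by the Galerkin equation on $\bigotimes U_k$.

In [LVW], step 3 is written as $\dot S=-PQF(t)S$, solved forwards from $S(t_0)=K(t_1)$. The two versions coincide for autonomous $F$.

**Theorem 2 (the integrator).** *Assume also (B), and let $\psi(0)=v+\rho Z$ as above. Almost surely there are $C,h_0>0$ such that for all ranks and all $h\le h_0$, the integrator started from the HOSVD satisfies*
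$$\|Y_n-\psi(nh)\|\le C\,\delta_{\mathbf r}(\psi(nh)),\qquad nh\le T.$$
*For nonautonomous $F$ and the forward version of step 3, the bound holds with an additional term $Ch$.*

The next theorem covers every initial state, including Hartree products. Let $\Lambda_m$ be the projection onto levels at most $m$.

**Theorem 3 (all initial states).** *Let $V$ be real analytic on $\mathbb T^d$, with $d\ge3$ and $p_i=1$. Choose $a>0$ so that (1) holds. There are $\kappa,C,R_0>0$, depending only on $V,T,d,a,s$, with the following property.*

*Let $\psi_0\in L^2$ have norm one, let $n$ be an integer, and let $R_0\le R\le\kappa n^{1/3}$. Put*
$$Y_0=\Lambda_{R/2}\psi_0+\varphi(R/2)\,\Lambda_nZ_R ,$$
*which almost surely has rank $r=2n-1$ in every mode. With probability at least $1-Ce^{-R}$, every Dirac–Frenkel solution from $Y_0$ satisfies*
$$\sup_{t\le T}\|Y(t)-\Phi(t)\psi_0\|\le\|\psi_0-\Lambda_{R/2}\psi_0\|+Ce^{-aR/3}.$$

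With $R=\kappa n^{1/3}$, the Borel–Cantelli lemma gives almost sure convergence for every $\psi_0$. The error is $O(r^{-\sigma/3})$ for $\psi_0\in H^\sigma$, and $O(e^{-cr^{1/3}})$ for analytic $\psi_0$.

**Some genericity is necessary.** The following is an instance of the familiar symmetry obstruction. Take $V=\cos x_1\cos x_2$ on $\mathbb T^3$. Let $\psi_0\ne0$ be analytic, of infinite rank in each mode, and supported on frequencies with $k_1,k_2$ even. For any HOSVD truncation $Y_0$, the tensor $F(t)Y_0$ has $k_1,k_2$ odd, so (2) gives $\mathcal P_{Y_0}F(t)Y_0=0$. Thus $Y(t)\equiv Y_0$ at every rank, although $\dot\psi(0)\ne0$.

**Scope.** The constants depend on $d$ and $T$, and in Theorems 1 and 2 on the initial state. We do not treat nonlinear equations, Coulomb potentials or $d=2$. Theorem 1 does not measure the gain from moving the orbitals, since paths with frozen orbitals are also admissible. We do not claim that the exponent $1/3$ is optimal.

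## 3. Density matrices of a generic solution

Fix a mode $i$ and drop it from $p,q,\omega,\Omega$. Put $\Omega_R=\max(\Omega,\omega(R))$ and $|u|_{i,R}=\|\Omega_Ru_{(i)}\|_{\rm op}$. In this section $c,C$ are deterministic and independent of $R$.

We have $\|\varphi_Ru\|^2\le\|u\|_\varphi^2+\varphi(R)^2\|u\|^2\le2\|\varphi_Ru\|^2$. By (A), the operators $F(t)$ and $\Phi(t)^{\pm1}$ are therefore bounded in the norm $\|\varphi_R\cdot\|$, uniformly in $R$. Consequently
$$c\varphi_R^{-2}\le\operatorname{Cov}(\Phi(t)Z_R)\le C\varphi_R^{-2},\qquad \operatorname{Cov}(F(t)\Phi(t)Z_R)\le C\varphi_R^{-2}. \tag{6}$$

Index the rows of an unfolding by $j$ and the columns by $l$, and put $\mu_j=\max(\lambda(j),R)$. The $(j,l)$ entry of $\Omega_R(Z_R)_{(i)}$ has variance
$$\pi_{jl}=\mu_j^{-q}\,\frac{\varphi(\mu_j)^2}{\varphi(\max(\mu_j,\lambda(l)))^2}.$$
There are $\asymp\mu^q$ columns of level at most $\mu$, and $2s>q$. Hence
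$$\pi_{jl}\le\mu_j^{-q},\qquad c\le\sum_l\pi_{jl}\le C. \tag{7}$$

We use a standard consequence of Gaussian concentration and a $\frac12$-net of the sphere [V]. Let $G$ be a centered Gaussian linear map from $\mathbb C^n$ to a Hilbert space. If $\mathbb E\|Gx\|^2\le\tau^2$ and $\mathbb E|\langle y,Gx\rangle|^2\le\sigma^2$ for all unit $x,y$, then
$$[G]_k:=(\mathbb E\|G\|_{\rm op}^k)^{1/k}\le C\big(\tau+\sigma\sqrt{n+k}\big),\qquad k\ge1. \tag{8}$$

**Lemma 4.** *Let $W$ be centered Gaussian with covariance at most $C\varphi_R^{-2}$, and put $N=\Omega_RW_{(i)}$. For every deterministic orthogonal projection $Q$ and every $1\le k\le R^q$,*
$$[NQN^*-\mathbb E\,NQN^*]_k\le C\theta,\qquad\theta=\Big(\frac{R^p+k}{R^q}\Big)^{1/2}.$$
*In particular, $\mathbb E\|N\|_{\rm op}^2\le C$ and $\mathbb P(\|N\|_{\rm op}>C)\le e^{-R^q}$.*

*Proof.* It suffices to treat finitely many rows, with constants independent of their number. Group the rows by level into $[1,R]$ for $m=0$, and $(2^{m-1}R,2^mR]$ for $m\ge1$. Let $N_m$ be the corresponding block of $NQ$. It has at most $C(2^mR)^p$ rows. By (7), unit vectors $x,y$ satisfy
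$$\mathbb E\|x^*N_m\|^2\le C,\qquad\mathbb E|x^*N_my|^2\le C(2^mR)^{-q}.$$
Put $\theta_m=2^{-m(q-p)/2}\theta$. Then (8) gives $[N_m]_k\le C(1+\theta_m)\le C$.

Let $\tilde N$ be an independent copy of $N$. For $m'\le m$, condition on $\tilde N$ and apply (8) to $N_m\tilde N_{m'}^*$. We may take
$$\sigma=C(2^mR)^{-q/2}\|\tilde N_{m'}\|_{\rm op},\qquad \tau=C\sigma(2^mR)^{p/2}.$$
This gives $[N_m\tilde N_{m'}^*]_k\le C\theta_m$. The case $m'>m$ is symmetric. Since $q>p$, summing over the blocks gives
$$[NQ\tilde N^*]_k\le C\sum_m(m+1)\theta_m\le C\theta.$$

The pair $\big((N+\tilde N)/\sqrt2,(N-\tilde N)/\sqrt2\big)$ has the same law as $(N,\tilde N)$. Together with Jensen's inequality, this gives the usual decoupling bound
$$[NQN^*-\mathbb E\,NQN^*]_k\le[NQN^*-\tilde NQ\tilde N^*]_k=[NQ\tilde N^*+\tilde NQN^*]_k\le C\theta.$$
The last assertions follow from $\mathbb E\,NN^*\le C$, with $k=1$ and $k=R^q$ respectively. ∎

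The next estimate allows a large deterministic shift. It works because the shift is close to a matrix whose rank is much smaller than $R^q$.

**Proposition 5.** *There are $c_1,c,C,R_0>0$ with the following property. Let $R\ge R_0$, and let $u$ be deterministic with $\|u\|_\varphi\le c_1R^q$. Put*
$$X(t)=\Omega_R\big(\Phi(t)(u+Z_R)\big)_{(i)}.$$
*With probability at least $1-Ce^{-R}$, we have $X(t)X(t)^*\ge cI$ for all $t\in[0,T]$.*

*Proof.* Fix $t$ and write $X=M+N$, where $M$ comes from $u$ and $N$ from $Z_R$. By (6) and (7), there is $b>0$ with
$$\mathbb E\,NN^*\ge b^2I. \tag{9}$$

At most $CR^p$ rows of $M$ have level at most $R$. The other rows form a matrix of squared Hilbert–Schmidt norm at most
$$R^{-q}\|\Phi(t)u\|_\varphi^2\le Cc_1^2R^q.$$
That matrix has at most $Cc_1^2R^q$ singular values above $b/4$. Removing their right singular vectors and the span of the low rows gives a deterministic projection $Q$ with
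$$\|MQ\|_{\rm op}\le b/4,\qquad \operatorname{rank}Q^\perp\le C(R^p+c_1^2R^q).$$

By (6) and (7), $\mathbb E\,NQ^\perp N^*\le CR^{-q}\operatorname{rank}Q^\perp$. This is at most $b^2/4$ if $c_1$ is small and $R_0$ is large. Apply Lemma 4 with $k=c_2R^q$ for a small $c_2>0$. Markov's inequality gives $NQN^*\ge b^2/2$ with probability at least $1-e^{-c_2R^q}$. On that event,
$$\|x^*X\|\ge\|x^*XQ\|\ge\Big(\frac b{\sqrt2}-\frac b4\Big)\|x\|\ge\frac b3\|x\|\quad\text{for all }x. \tag{10}$$

It remains to make this uniform in time. By (6) and Lemma 4,
$$\mathbb E\|\dot X(t)\|_{\rm op}^2\le C(1+\|\varphi_Ru\|^2)\le e^{CR}.$$
By the Markov and Cauchy–Schwarz inequalities, outside an event of probability $e^{-R}$ we have
$$\|X(t)-X(t')\|_{\rm op}\le e^{CR}|t-t'|^{1/2}\quad\text{for all }t,t'.$$
So (10) on a grid of $e^{CR}$ points implies $\|x^*X(t)\|\ge b\|x\|/6$ for all $t$. Since $q>1$, the union bound over the grid is $e^{CR-c_2R^q}\le Ce^{-R}$. ∎

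**Proposition 6.** *Let $\psi(0)=v+\rho Z$ as in Theorem 1. Almost surely there are $0<\alpha\le\beta<\infty$ such that, for all $i$ and all $t\le T$,*
$$\alpha\,\Omega_i^{-2}\le\gamma_i(\psi(t))\le\beta\,\Omega_i^{-2},\qquad\int_0^T|\dot\psi|_i\,dt<\infty. \tag{11}$$

*Proof.* By scaling, take $\rho=1$. Lemma 4 with $R=1$ and (6) bound $\mathbb E|\psi(0)|_i^2$ and $\mathbb E|\dot\psi(t)|_i^2$ uniformly in $t$. Thus the integral is almost surely finite, and so is $\sup_t|\psi(t)|_i$. This is the upper bound.

For the lower bound, realize $Z$ as $Z_R+Z_R'$, where $Z_R'$ is an independent Gaussian with covariance $\varphi^{-2}-\varphi_R^{-2}$. It is supported on levels at most $R$, so $\mathbb E\|Z_R'\|_\varphi^2\le CR^D$. Since $D<2q$,
$$\mathbb P\big(\|v+Z_R'\|_\varphi>c_1R^q\big)\to0\qquad(R\to\infty).$$
Condition on $Z_R'$ and apply Proposition 5. With probability tending to one,
$$\gamma_i(\psi(t))\ge c\,\Omega_R^{-2}\ge c\,\big(\omega(1)/\omega(R)\big)^2\,\Omega^{-2}\quad\text{for all }t\le T.$$
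The probability that some $\alpha>0$ works does not depend on $R$. It therefore equals one. ∎

**Identical particles.** The projection $\mathcal S$ commutes with $\varphi_R$ and $\Phi(t)$. With $\mathcal SZ_R$ in place of $Z_R$, the upper bounds in (6) persist, and the lower bound becomes $c\,\mathcal S\varphi_R^{-2}$. The lower bound was used only for (9), so it suffices to check (9) at $t=0$.

At $t=0$ the matrix $\mathbb E\,NN^*$ is diagonal, because the law is invariant under $U^{\otimes d}$ for diagonal unitaries $U$. Its $j$th entry is at least $\frac1{d!}\sum_l\pi_{jl}$, summed over those $l$ for which $(j,l)$ has distinct entries. For large $R$, these include at least half of the $l$ with $\lambda(l)\le\mu_j$. Hence (9) and Proposition 6 hold in this case too.

## 4. Proofs of Theorems 1 and 2

Fix an initial state for which (11) holds. Constants may now depend on it. Let $P$ be any orthogonal projection acting in mode $i$. Then
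$$\|P^\perp u\|\le\|P^\perp\Omega_i^{-1}\|\,|u|_i,\qquad \|P^\perp\psi(t)\|^2=\operatorname{tr}\big(P^\perp\gamma_i(\psi(t))\big)\ge\alpha\|P^\perp\Omega_i^{-1}\|^2.$$
Combining these gives the key inequality
$$\|P^\perp u\|\le\alpha^{-1/2}\,|u|_i\,\|P^\perp\psi(t)\|. \tag{12}$$

**Proof of Theorem 1.** Let $Y$ be admissible and put $e=\|Y-\psi\|$. Since $P_i^\perp Y=0$, we have $\|P_i^\perp\psi\|\le e$. Also $\|(I-\Pi)u\|\le\sum_i\|P_i^\perp u\|$. By (4) and (12), almost everywhere,
$$\dot e\le Le+\|(I-\Pi)FY\|\le2Le+\sum_i\|P_i^\perp\dot\psi\|\le\Big(2L+\alpha^{-1/2}\sum_i|\dot\psi|_i\Big)e. \tag{13}$$
The coefficient is integrable by (11). Gronwall's lemma proves (a).

Let $\tau_i(t)$ be the sum of the eigenvalues of $\gamma_i(\psi(t))$ beyond the $r_i$ largest. The Eckart–Young theorem and the HOSVD give
$$\max_i\tau_i(t)\le\delta_{\mathbf r}(\psi(t))^2\le\sum_i\tau_i(t).$$
By (11) and the min–max principle, $\tau_i(0)\le(\beta/\alpha)\tau_i(t)$. The HOSVD starting value therefore satisfies
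$$\|Y(0)-\psi(0)\|^2\le\sum_i\tau_i(0)\le\frac{d\beta}{\alpha}\,\delta_{\mathbf r}(\psi(t))^2. \tag{14}$$
Together with (a), this proves (b). Convergence follows from (a). ∎

The same comparison gives the exact rate. For example, if $a=0$, $p_i=p$ and $r_i=r$, then the MCTDH error and the best-approximation error are both $\asymp r^{-(s-D/2)/p}$.

**Proof of Theorem 2.** Consider steps 1–3 in mode $i$, with incoming error $e=\|Y-\psi(t_0)\|$. Define a comparison path by
$$\dot\chi=QF\chi,\qquad\chi(t_0)=\psi(t_0).$$
Then $\|K-\chi\|\le e^{Lh}e$ on $[t_0,t_1]$. The projection $Q$ acts on the right of the mode-$i$ unfolding, so it does not increase $|\cdot|_i$. By (B) and (11), $|\dot\chi|_i\le Le^{Lh}\sqrt\beta$.

Let $P$ be the new projection from step 2, and put $z=\|P^\perp\psi(t_0)\|$. Inequality (12) gives $\|P^\perp\dot\chi\|\le Cz$. Since $P^\perp K(t_1)=0$,
$$z\le\|P^\perp\chi(t_1)\|+Chz\le e^{Lh}e+Chz.$$
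Thus $z\le Ce$ for $h\le h_0$, where $h_0$ does not depend on the rank. It follows that
$$\|P^\perp\dot K\|\le\|P^\perp\dot\chi\|+L\|K-\chi\|\le Ce .$$

Now
$$\frac d{dt}(K-S)=PQF(K-S)+P^\perp\dot K,\qquad(K-S)(t_1)=0.$$
Hence $\|S(t_0)-Y\|\le Che$. So steps 1–3 multiply the distance to $\psi(t_0)$ by at most $1+Ch$.

The final Galerkin step is an admissible path, and $|\dot\psi|_i\le L\sqrt\beta$. By (13), it multiplies the error by at most $e^{Ch}$. Altogether,
$$\|Y_n-\psi(nh)\|\le e^{CT}\|Y_0-\psi(0)\|,$$
and (14) gives the first assertion.

Both versions of step 3 return
$$K(t_1)-\int_{t_0}^{t_1}PQF(t)K(t_1)\,dt+O\big(h^2\|K(t_1)\|\big).$$
The forward version therefore adds at most $Ch^2(1+e)$ per step. This gives the second assertion. ∎

## 5. Proof of Theorem 3

The coefficient in (13) becomes large when the perturbation is small. We use the sharper inequality (3) to replace it by the speed of a moving row space. The total distance travelled by that space is bounded by a polynomial degree.

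Constants in this section are independent of $R$, $n$ and $\psi_0$. We take $R_0$ large and $\kappa\le1$.

**Step 1: a good event.** Put
$$u=\Lambda_{R/2}\psi_0/\varphi(R/2),\qquad\chi(t)=\Phi(t)(u+Z_R).$$
Then $\|u\|_\varphi\le1$. The Dirac–Frenkel equation is homogeneous, so we may divide $Y$ by $\varphi(R/2)$. After this rescaling, $Y(0)=\Lambda_n\chi(0)$.

By Lemma 4 and Proposition 5, with probability at least $1-Ce^{-R}$ we have, in every mode,
$$|Z_R|_{i,R}\le C,\qquad X(t)X(t)^*\ge cI\quad(t\le T),\qquad\text{where }X=\Omega_R\chi_{(i)}. \tag{15}$$
We work on this event.

The verification of (B) under (1) applies equally to $|\cdot|_{i,R}$, uniformly in $R$. Thus $\Phi(t)Z_R$ and its derivative are bounded in these norms. Also $\Phi(t)u$ and its derivative are bounded in $\|\cdot\|_\varphi$. In particular, the rows of $X$ and $\dot X$ of level above $R$ form operators of norm at most $C$.

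Since $\sum_{\lambda(j)>m}\omega(\lambda(j))^{-2}\le Ce^{-2am}$ and $\|\Omega_R^{-1}\|\le Ce^{-aR}$, the same bounds give, for $m\ge R$,
$$\|\Lambda_m^\perp\chi\|+\|\Lambda_m^\perp\dot\chi\|\le Ce^{-am},\qquad\|Z_R\|\le Ce^{-aR},\qquad\|\chi\|+\|\dot\chi\|\le C. \tag{16}$$

**Step 2: polynomial approximation in time.** Let $\Lambda=\Lambda_{3R}$, and solve $\dot\xi=\Lambda F\Lambda\xi$ with $\xi(0)=\Lambda\chi(0)$. Then
$$\frac d{dt}(\chi-\xi)=\Lambda F\Lambda(\chi-\xi)+\Lambda^\perp\dot\chi+\Lambda F\Lambda^\perp\chi .$$
By (16), $\|\chi-\xi\|_{C^1([0,T];\mathcal H)}\le Ce^{-3aR}$.

The function
$$\xi(z)=e^{\mathrm iz\Lambda H_0\Lambda}e^{-\mathrm iz\Lambda(H_0+V)\Lambda}\xi(0)$$
is entire, takes values in a finite-dimensional space, and satisfies $\|\xi(z)\|\le Ce^{CR^2|z|}$. By Cauchy's estimates, a Taylor polynomial $\hat\xi$ of degree at most $CR^2$ approximates it in $C^1[0,T]$ to within $e^{-3aR}$.

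Fix a mode and put $w=\omega(R)$. Let $X_{\rm low}$ be $X$ with the rows of level above $R$ set to zero. Let $G$ be $w\,\hat\xi_{(i)}$ with the same rows set to zero. Since $w^2e^{-3aR}\le C$,
$$\|G-X_{\rm low}\|_{\rm op}+\|\dot G-\dot X_{\rm low}\|_{\rm op}\le C/w. \tag{17}$$
Together with Step 1, this gives
$$\|X-G\|_{\rm op}+\|\dot X-\dot G\|_{\rm op}\le C,\qquad\|\dot G\|_{\rm op}\le Cw. \tag{18}$$
By (15) and (17), the $\nu\le2R$ low rows of $G(t)$ form a matrix whose smallest singular value is at least some $c>0$. Let $\Theta(t)$ be the orthogonal projection onto their span, so that $G=G\Theta$.

**Step 3: the length of the row-space curve.** We claim that
$$\int_0^T\|\dot\Theta\|_{\rm op}\,dt\le CR^3. \tag{19}$$
Let $f(t)$ be the exterior product of the $\nu$ low rows. It is a vector polynomial of degree at most $CR^3$ with no zero on $[0,T]$.

Gram–Schmidt gives $f/\|f\|=f_1\wedge\dots\wedge f_\nu$ with smooth orthonormal rows $f_k$. Differentiate this identity and use $\dot f_k\Theta^\perp=f_k\dot\Theta$ to obtain
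$$\Big\|\frac d{dt}\frac f{\|f\|}\Big\|^2\ge\sum_k\|\dot f_k\Theta^\perp\|^2=\|\Theta\dot\Theta\|^2\ge\|\dot\Theta\|_{\rm op}^2.$$
The last inequality holds because $\dot\Theta$ is self-adjoint and off-diagonal with respect to $\Theta$.

Regard $f/\|f\|$ as a curve on a real unit sphere. By Crofton's formula [EK], its length is $\pi$ times the expected number of zeros in $[0,T]$ of $\operatorname{Re}\langle g,f(t)\rangle$, where $g$ is a uniformly random unit vector. Almost surely this number is at most $\deg f$. This proves (19).

**Step 4: the normal component.** Put $e=\|Y-\chi\|$, and let $P,Q$ project onto the column and row spaces of $Y_{(i)}$. Then $\|P^\perp\chi_{(i)}\|\le e$ and $\|\chi_{(i)}Q^\perp\|\le e$.

Since $\chi_{(i)}=\Omega_R^{-1}X$, the bounds (15) and (18) give
$$\|P^\perp\Omega_R^{-1}\|\le Ce,\qquad\|P^\perp\Omega_R^{-1}G\|\le Ce .$$
The lower bound on the singular values of $G$, together with (17), gives
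$$\|\Theta Q^\perp\|_{\rm op}\le C\|GQ^\perp\|_{\rm op}\le C(w^{-1}+we).$$

Differentiating $G=G\Theta$ yields
$$\dot X=(\dot X-\dot G)+G\dot\Theta+\dot G\Theta.$$
Multiply on the left by $P^\perp\Omega_R^{-1}$ and on the right by $Q^\perp$. The three terms are then bounded by $Ce$, $Ce\|\dot\Theta\|_{\rm op}$ and $Cew(w^{-1}+we)$ respectively. Hence
$$\|P^\perp\dot\chi_{(i)}Q^\perp\|\le C\big(1+\|\dot\Theta\|_{\rm op}+w^2e\big)e. \tag{20}$$

**Step 5: conclusion.** We have $\dot Y-\dot\chi=\mathcal P_YF(Y-\chi)-(I-\mathcal P_Y)\dot\chi$. Write $\Theta_i$ for the projection constructed in mode $i$. By (3) and (20),
$$\dot e\le C\Big(1+\sum_i\|\dot\Theta_i\|_{\rm op}+w^2e\Big)e.$$
By (16), $e(0)\le C\exp(-an)$. As long as $w^2e\le1$, the bound (19) gives
$$e(t)\le C\exp(-an+CR^3)\le C\exp(-an/2),$$
provided $\kappa$ is small. Since $n\ge R^3$ and $w\le\exp(CR)$, this implies $w^2e\le\frac12$ for large $R_0$. By continuity, the bound holds on all of $[0,T]$.

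Undo the rescaling and use that $\Phi(t)$ is unitary. The total error is at most
$$\|\psi_0-\Lambda_{R/2}\psi_0\|+\varphi(R/2)\big(\|Z_R\|+C\exp(-an/2)\big).$$
By (16), the second term is at most $C\exp(-aR/3)$. ∎

## 6. Solutions exist on the whole interval

**Proposition 7.** *Under (A), every $Y_0\in\mathcal H$ of rank at most $\mathbf r$ is the starting value of a Dirac–Frenkel solution of rank at most $\mathbf r$ on $[0,T]$.*

*Proof.* Write $g=\dot Y-FY$ for the residual. By (2), the condition $\mathcal P_Yg=0$ is equivalent to
$$g_{(i)}Y_{(i)}^*=0\quad(i=1,\dots,d),\qquad\big(\gamma_1(Y)\otimes\dots\otimes\gamma_d(Y)\big)g=0. \tag{21}$$
These conditions are polynomial in $Y$ and linear in $g$. They, and the rank bound, survive limits in which $Y$ converges uniformly and $g$ converges weakly in $L^2(0,T;\mathcal H)$.

*Finite dimensions.* Replace $F$ by $\Lambda_mF\Lambda_m$ and $Y_0$ by $\Lambda_mY_0$. For orthonormal factors $U_i$ and core $B$, solve the regularized equations
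$$\dot B=\Big(\bigotimes_iU_i^*\Big)FY,\qquad\dot U_i=(I-U_iU_i^*)(FY)_{(i)}Y_{(i)}^*(\gamma_i(Y)+\eta)^{-1}U_i .$$
They are locally Lipschitz and preserve orthonormality. They give (2) with (5) in place of $Q_i$, so $\|\dot Y\|\le L\|Y\|$ and the solution is global.

The second condition in (21) holds exactly. For the first, we have
$$\|g_{(i)}Y_{(i)}^*\|\le\|FY\|\,\big\|Y_{(i)}^*\,\eta(\gamma_i(Y)+\eta)^{-1}\big\|_{\rm op}\le\tfrac12\sqrt\eta\,\|FY\|.$$
Letting $\eta\to0$, the Arzelà–Ascoli theorem gives a path $Y^m$ that satisfies (21) for the truncated equation. Its Lipschitz constant is bounded independently of $m$.

*Removing the truncation.* As in the regularity theory of [KL07], we use that one-mode operators map $Y$ into its tangent space. Let $b=\min(\varphi/M,1)$, and let $b_i$ be the same function of the level in mode $i$ alone. Then $b=\max_ib_i$. Splitting $u$ into the parts where $\varphi<M$ and $\varphi\ge M$ shows that (A) implies $\|bFu\|\le\sqrt2L\|bu\|$.

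By (21), the residual is orthogonal to $b_i^2Y^m$. Therefore
$$\frac d{dt}\sum_i\|b_iY^m\|^2\le C\sum_i\|b_iY^m\|^2.$$
It follows that $\|\mathbf 1_{\{\varphi\ge M\}}Y^m(t)\|\le C\|bY_0\|$. The right side tends to zero as $M\to\infty$, uniformly in $m$ and $t$. So the paths lie in a compact subset of $\mathcal H$. A subsequence converges uniformly to a Lipschitz path $Y$ satisfying (21).

*Tangency.* All but countably many times $t$ are limits of other times $t_k$ at which $Y$ has the same multilinear rank as $Y(t)$. Let $P_i,Q_i$ belong to $Y(t)$. Equality of the ranks makes the Schur complement vanish, so
$$P_i^\perp Y(t_k)_{(i)}Q_i^\perp=O(|t_k-t|^2).$$
If $Y$ is differentiable at $t$, then (3) gives $\dot Y=\mathcal P_Y\dot Y$. Together with (21), this yields $\dot Y=\mathcal P_YFY$ almost everywhere. ∎
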